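\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath,mathtools}
\usepackage{amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{definition}

\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{dfn}{Definition}
\newtheorem*{rmk}{Remarks}
\newtheorem*{que}{Questions}

\title{Homogeneous Cantor Spectrum Diagonals in $\mathcal{O}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L05, 46L35}
\keywords{Cartan subalgebra, C$^*$-diagonal, Cuntz algebra, property A}

\begin{document}
\begin{abstract}
We prove counterparts for Cartan subalgebras of Kirchberg's existence and uniqueness theorems for embeddings into $\mathcal{O}_2$. Call a C$^*$-diagonal homogeneous if any two closed embeddings of a Cartan pair into it are approximately unitarily equivalent via normalisers. Every separable, unital, nuclear Cartan pair has a closed embedding into a homogeneous Cantor spectrum diagonal in $\mathcal{O}_2$, and two such diagonals are conjugate precisely when each has a closed embedding into the other.
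\end{abstract}

\maketitle

\noindent
By a theorem of Connes, Feldman and Weiss, an injective factor with separable predual has only one Cartan subalgebra up to automorphisms (\cite{CFW}). The corresponding C$^*$-algebraic notions are due to Kumjian and Renault (\cite{Kum}, \cite{Ren}). A maximal abelian subalgebra $D$ of a unital C$^*$-algebra $A$ is a \textit{Cartan subalgebra} if it is the range of a faithful conditional expectation $\Psi$ and if its \textit{normalisers}, the elements $n$ with $nDn^*\cup n^*Dn\subset D$, span a dense subspace of $A$. It is a \textit{diagonal} if in addition $x\circ\Psi$ is the only state extending $x$, for each character $x$ of $D$.

Existence of such subalgebras is by now well understood for classifiable C$^*$-algebras. Li constructed diagonals in the stably finite case (\cite{Li}). Sibbel and Winter found a diagonal with Cantor spectrum in the Cuntz algebra $\mathcal{O}_2$ (\cite{SW}), and Evington and Sibbel developed this construction to obtain diagonals in all Kirchberg algebras satisfying the UCT (\cite{ES1}, \cite{ES2}). Much less can be said about uniqueness. The standard diagonals of AF algebras are classified by K-theory (\cite{Kri}), and the standard Cartan subalgebras of simple Cuntz--Krieger algebras, which are not diagonals, by K-theory and a determinant (\cite{MM}). On the other hand, every unital UCT Kirchberg algebra has infinitely many non-conjugate Cartan subalgebras with Cantor spectrum (\cite{LR}), and even the CAR algebra has non-standard Cantor spectrum diagonals (\cite{KW}). The structure theory envisaged in \cite{SW} therefore has to single out classes of diagonals for which uniqueness theorems hold. As far as we know, no such class has been identified in a purely infinite C$^*$-algebra.

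For $\mathcal{O}_2$ itself, the basic structural facts are three theorems of Kirchberg (see \cite{KP}). Every separable, unital, exact C$^*$-algebra embeds unitally into $\mathcal{O}_2$; any two such embeddings are approximately unitarily equivalent; and $\mathcal{O}_2$ is the only simple, separable, unital, nuclear C$^*$-algebra with approximately central unital copies of $\mathcal{O}_2$. We will show that $\mathcal{O}_2$ has Cantor spectrum diagonals for which the uniqueness theorem holds with \emph{normalising} unitaries, that there are enough of them to accommodate every separable, unital, nuclear Cartan pair, and that they are determined by the pairs they accommodate.\newline

Throughout, a \textit{pair} $(D\subset A)$ is a Cartan subalgebra of a non-zero, separable, unital C$^*$-algebra; it is \textit{nuclear} if $A$ is. We write $\mathcal{N}_A(D)$ for the set of normalisers. The conditional expectation of a pair is unique (\cite{Ren}) and is always denoted by $\Psi$. For a normaliser $n$ one has $n^*n\in D$ and $\Psi(nan^*)=n\Psi(a)n^*$ for all $a\in A$. Finite families are allowed to have repetitions, and $\N$ contains $0$.

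\begin{dfn}
An \textit{embedding} $\varphi:(C\subset B)\to(D\subset A)$ of pairs is a unital injective $^*$-homomorphism $B\to A$ with $\varphi(\mathcal{N}_B(C))\subset\mathcal{N}_A(D)$ and $\Psi\varphi=\varphi\Psi$. It is \textit{closed} if for all $a\in A$ and $\varepsilon>0$ there is a finite family $F$ in $\mathcal{N}_B(C)$ such that
\begin{equation}\label{closed}
|\Psi(\varphi(n)^*a)|\le\varepsilon\mathbf{1}+\sum_{f\in F}|\Psi(\varphi(n^*f))|\quad\text{for all contractions }n\in\mathcal{N}_B(C).
\end{equation}
For two embeddings $\alpha,\beta:(C\subset B)\to(D\subset A)$ we write $\alpha\approx\beta$ if there are unitaries $u_k\in\mathcal{N}_A(D)$ with $u_k\alpha(b)u_k^*\to\beta(b)$ for all $b\in B$. The pair $(D\subset A)$, or just $D$, is \textit{homogeneous} if $\alpha\approx\beta$ for any two closed embeddings $\alpha,\beta$ of any pair into $(D\subset A)$.
\end{dfn}

Embeddings in this sense are the connecting maps used by Barlak and Li to form inductive limits of Cartan pairs (see \cite[Theorem 1.10]{Li}). The open supports of the elements $\varphi(n)$ fill out an open subgroupoid of the groupoid of $(D\subset A)$, and \eqref{closed} expresses that this subgroupoid is also closed; we will only use the inequality. Inclusions of tensor factors are closed, and so are the inclusions of crossed products by free actions which come from subgroups or from factor maps. Closedness cannot be dropped from the definition of homogeneity, as we show in Remark (i).

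Let us describe the argument. Its core is a version for nuclear pairs of the Higman--Neumann--Neumann theorem (\cite{HNN}): two closed embeddings become conjugate, by a unitary normaliser, in a larger nuclear pair. To prove this we represent the pair on its orbits and glue copies of these orbits along a forest, so that the gluing map is the required unitary. The difficulty is to retain nuclearity. We do so by showing that the glued space has Yu's property A, in the spirit of the results of Bell and Tu on groups acting on trees (\cite{Bel}, \cite{Tu}). As in the work of R{\o}rdam and Sierakowski (\cite{RS}), a separable piece of the uniform Roe algebra then provides a diagonal. A chain argument, familiar from the construction of existentially closed groups, produces a homogeneous diagonal. Finally, homogeneity yields approximately central copies of $\mathcal{O}_2$, and we identify the ambient algebra through Kirchberg's theorem, as is done in \cite{SW}.

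\begin{thm}
\begin{enumerate}
\item[(i)] Every nuclear pair has a closed embedding into $(D\subset\mathcal{O}_2)$ for some homogeneous diagonal $D$ with Cantor spectrum.
\item[(ii)] $\mathcal{O}_2$ is the only separable, unital, nuclear C$^*$-algebra which contains a homogeneous diagonal with Cantor spectrum.
\item[(iii)] Two homogeneous diagonals in $\mathcal{O}_2$ are conjugate by an automorphism if and only if each of the two pairs has a closed embedding into the other.
\item[(iv)] There are continuum many conjugacy classes of homogeneous Cantor spectrum diagonals in $\mathcal{O}_2$, and no single diagonal can serve in (i) for all nuclear pairs.
\end{enumerate}
\end{thm}

No assumption on the spectrum, the twist or the isotropy is made in (i). We begin the proof with some permanence properties.

\begin{lem}\label{Permanence}
\begin{enumerate}
\item[(a)] Isomorphisms of pairs are closed embeddings, and so are compositions of closed embeddings and the map $A\to A\oplus A\oplus A$, $a\mapsto(a,a,a)$.
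\item[(b)] The inductive limit of a sequence of diagonal pairs along closed embeddings is a diagonal pair, and the canonical maps into it are closed embeddings.
\end{enumerate}
\end{lem}

\begin{proof}
For a given embedding $\varphi$, consider those $a\in A$ for which \eqref{closed} can be achieved for every $\varepsilon>0$. They form a closed linear subspace which contains $\varphi(\mathcal{N}_B(C))$. This settles the case of isomorphisms, and applying it to the identity in each coordinate settles the map $a\mapsto(a,a,a)$.

Let $\varphi$ and $\psi$ be closed embeddings such that $\psi\varphi$ is defined. Given $a$ and $\varepsilon$, choose a non-empty family $F$ for $\psi$, $a$ and $\varepsilon$, and for each $f\in F$ choose a family $F_f$ for $\varphi$, $f$ and $\varepsilon/|F|$. For every contractive normaliser $n$ we get
\begin{equation*}
|\Psi(\psi\varphi(n)^*a)|\le\varepsilon\mathbf{1}+\sum_{f\in F}\psi\big(|\Psi(\varphi(n)^*f)|\big)\le2\varepsilon\mathbf{1}+\sum_{f\in F}\sum_{g\in F_f}|\Psi(\psi\varphi(n^*g))|.
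\end{equation*}

By \cite[Theorem 1.10]{Li}, an inductive limit of diagonal pairs along embeddings is a diagonal pair. Its expectation is the limit of the given ones, and normalisers at finite stages normalise the limit diagonal. The canonical map from a given stage satisfies \eqref{closed} for all $a$ from later stages by (a), and these elements are dense.
\end{proof}

Let $\Omega$ be a countable set. For $t\in\mathcal{B}(\ell^2(\Omega))$ we write $t(\omega',\omega)=\langle t\delta_\omega,\delta_{\omega'}\rangle$, and $\Delta(t)\in\ell^\infty(\Omega)$ denotes the diagonal part of $t$. We call $t$ \textit{monomial} if each row and each column of its matrix has at most one non-zero entry. A \textit{monomial representation} of a pair $(D\subset A)$ is a unital $^*$-homomorphism $\pi:A\to\mathcal{B}(\ell^2(\Omega))$ which sends normalisers to monomial operators and satisfies $\Delta\pi=\pi\Psi$. The composition of an embedding with a monomial representation is again a monomial representation.

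In this situation, the \textit{character of} $\omega\in\Omega$ is the character $\chi_\omega(d)=\pi(d)(\omega,\omega)$ of $D$. The \textit{orbit} of $\omega$ consists of all $\omega'$ such that $\pi(n)(\omega',\omega)\neq0$ for some normaliser $n$. Since normalisers are closed under products and adjoints, the orbits partition $\Omega$.

\begin{lem}\label{Monomial}
Let $\pi$ be a monomial representation of $(D\subset A)$ on $\ell^2(\Omega)$.
\begin{enumerate}
\item[(a)] Suppose that $\omega\in\Omega$ has the same character as a point $\tilde\omega$ of a second monomial representation $\tilde\pi$, and let $O$ and $\tilde O$ be the orbits of these points. Then there is a unitary $\ell^2(O)\to\ell^2(\tilde O)$ which intertwines $\pi$ and $\tilde\pi$, sends $\delta_\omega$ to $\delta_{\tilde\omega}$, and sends basis vectors to multiples of basis vectors.
\item[(b)] If $\varphi$, $a$, $\varepsilon$ and $F$ satisfy \eqref{closed}, and if $\omega,\omega'$ lie in one orbit of $\pi\varphi$, then
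\begin{equation*}
|\pi(a)(\omega',\omega)|\le\varepsilon+\sum_{f\in F}|\pi\varphi(f)(\omega',\omega)|.
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
(a) The vector $\delta_\omega$ has cyclic subspace $\ell^2(O)$ and vector state $\chi_\omega\circ\Psi$, and likewise for $\delta_{\tilde\omega}$. So $\pi(a)\delta_\omega\mapsto\tilde\pi(a)\delta_{\tilde\omega}$ extends to an intertwining unitary. Each basis vector of $\ell^2(O)$ has the form $\pi(n)\delta_\omega$ for a normaliser $n$, and $\tilde\pi(n)\delta_{\tilde\omega}$ is a multiple of a basis vector.

(b) Choose a normaliser $m$ with $\pi\varphi(m)\delta_\omega=\delta_{\omega'}$, and put $n=m\,h(m^*m)$, where $h(t)=\min\{1,t^{-1/2}\}$ and $h(0)=1$. Then $n$ is a contractive normaliser with $\pi\varphi(n)\delta_\omega=\delta_{\omega'}$. Hence $\chi_\omega(\Psi(\varphi(n)^*a'))=\pi(a')(\omega',\omega)$ for all $a'\in A$, and it remains to apply $\chi_\omega$ to \eqref{closed}.
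\end{proof}

All our metrics take values in $\N\cup\{\infty\}$. A metric space has \textit{bounded geometry} if for each $r\in\N$ the cardinalities of the balls of radius $r$ are bounded. It has \textit{property A} if for all $r\in\N$ and $\varepsilon>0$ there are $s\in\N$ and probability measures $\mu_\omega$, supported in the ball of radius $s$ around $\omega$, such that $\|\mu_\omega-\mu_{\omega'}\|_1\le\varepsilon$ whenever $d(\omega,\omega')\le r$. The next two lemmas pass from nuclear pairs to such spaces and back. Both are variations on well-known facts (cf.\ \cite{STY} and \cite[Chapter 5]{BO}).

\begin{lem}\label{Geometry}
Let $(D\subset A)$ be a nuclear pair, and let $X$ be the spectrum of $D$. For each $x\in X$ there are a countable set $\Omega_x$ with a metric $d$ taking finite values, and a monomial representation $\pi_x$ on $\ell^2(\Omega_x)$ in which some point has character $x$, such that the following hold with all choices independent of $x$.
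\begin{enumerate}
\item[(a)] $\Omega_x$ has bounded geometry and property A.
\item[(b)] For $a\in A$ and $\varepsilon>0$ there is $r$ such that $|\pi_x(a)(\omega',\omega)|<\varepsilon$ whenever $d(\omega,\omega')>r$.
\item[(c)] For each $r$ there is a finite family $F$ of normalisers such that
\begin{equation*}
\sum_{f\in F}|\pi_x(f)(\omega',\omega)|\ge1\quad\text{whenever }d(\omega,\omega')\le r.
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
By Renault's theorem (\cite{Ren}), the pair has the form $(\mathcal{C}(X)\subset\mathrm{C}^*_r(G,\Sigma))$ for a second-countable, locally compact, Hausdorff, \'etale groupoid $G$ with unit space $X$ and a twist $\Sigma$. The expectation is restriction to $X$. Each $a\in A$ is a section of a line bundle over $G$, whose pointwise modulus $\hat a$ lies in $\mathcal{C}_0(G)$, and $a$ is a normaliser if and only if $\{\hat a>0\}$ is a bisection. Let $\Omega_x=G_x$ be the set of arrows with source $x$, and let $\pi_x$ be the regular representation, written with respect to a choice of unit vectors in the fibres of the line bundle. It is monomial, the unit $x$ has character $x$, and
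\begin{equation*}
|\pi_x(a)(\gamma',\gamma)|=\hat a(\gamma'\gamma^{-1}).
\end{equation*}

Choose compact symmetric sets $X=L_0\subset L_1\subset\ldots$ whose interiors cover $G$, and put $K_0=X$ and $K_r=(L_r)^r$ for $r\ge1$. Then $K_rK_s\subset K_{r+s}$, so $d(\gamma,\gamma')=\min\{r\mid\gamma'\gamma^{-1}\in K_r\}$ is a metric on $G_x$. Every compact set lies in some $K_r$, which gives (b). Each $K_r$ is covered by finitely many bisections $\{\hat f>1\}$ with $f$ a normaliser, which gives (c) and bounded geometry.

Since $A$ is nuclear, $G$ is amenable (\cite{Tak}). As $X$ is compact, this means that for all $r$ and $\varepsilon$ there is a non-negative $g\in\mathcal{C}_c(G)$ which sums to $1$ over each $G_y$ and satisfies
\begin{equation*}
\sum_{\eta\in G_y}|g(\eta)-g(\eta\kappa)|\le\varepsilon
\end{equation*}
for every $\kappa\in K_r$, where $y$ denotes the range of $\kappa$. The measures $\mu_\gamma(\xi)=g(\xi\gamma^{-1})$ on $G_x$ witness property A.
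\end{proof}

For a countable space $\Omega$ of bounded geometry, the uniform Roe algebra $\mathrm{C}^*_u(\Omega)$ is the closure of the operators $t$ of \textit{finite propagation}, meaning that $t(\omega',\omega)=0$ once $d(\omega,\omega')$ exceeds some $r\in\N$. A \textit{partial translation} is a monomial operator of finite propagation with entries in $\{0,1\}$. The set of pairs at distance at most $r$ is a finite union of graphs of partial bijections, so the partial translations span a dense subspace of $\mathrm{C}^*_u(\Omega)$.

\begin{lem}\label{Roe}
Let $\Omega$ be countable, with bounded geometry and property A. Every separable subset of $\mathrm{C}^*_u(\Omega)$ lies in a separable, nuclear, unital subalgebra $A'$ such that $D'=A'\cap\ell^\infty(\Omega)$ is a diagonal in $A'$ with expectation $\Delta$ and totally disconnected spectrum. Moreover, $A'$ is the closed span of the partial translations it contains, and all its monomial elements normalise $D'$.
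\end{lem}

\begin{proof}
We first recall why $\mathrm{C}^*_u(\Omega)$ is nuclear. Take $s$ and $(\mu_\omega)$ for given $r$ and $\varepsilon$, and define $h_z\in\ell^\infty(\Omega)$ by $h_z(\omega)=\mu_\omega(z)^{1/2}$. Then $h_z$ is supported in the ball $Y_z$ of radius $s$ around $z$, and $\sum_zh_z^2=1$. The map $t\mapsto\sum_zh_zth_z$ on $\mathrm{C}^*_u(\Omega)$ factors, by unital completely positive maps, through the subhomogeneous algebra $\prod_z\mathcal{B}(\ell^2(Y_z))$. It multiplies the entry at $(\omega',\omega)$ by $\langle\mu_\omega^{1/2},\mu_{\omega'}^{1/2}\rangle$, a number between $1-\frac12\|\mu_\omega-\mu_{\omega'}\|_1$ and $1$. So it moves partial translations of propagation at most $r$ by at most $\varepsilon$, and nuclearity follows.

Call a countable set $\mathcal{S}$ of partial translations \textit{saturated} if it contains $\mathbf{1}$, is closed under products and adjoints, and contains for each $v\in\mathcal{S}$ diagonal projections $p_0,\ldots,p_3$ with
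\begin{equation}\label{paving}
\sum_ip_i=\mathbf{1}\quad\text{and}\quad\sum_ip_ivp_i=\Delta(v)=p_0.
\end{equation}
Such projections always exist: let $p_0$ correspond to the fixed points of $v$, and colour the remaining points with three colours so that $v$ changes the colour. Hence every separable subset of $\mathrm{C}^*_u(\Omega)$ lies in the closed span of a saturated set. It also lies in a separable nuclear subalgebra, obtained by repeatedly adjoining the ranges of countably many completely positive approximations. Alternating the two enlargements and taking the union, we find a saturated set $\mathcal{S}$ whose closed span $A'$ is nuclear and contains the given subset.

By \eqref{paving}, $\Delta$ is a faithful expectation of $A'$ onto $D'$, and $D'$ is generated by projections. If $t\in A'$ is monomial, then $tD't^*$ and $t^*D't$ lie in $A'\cap\ell^\infty(\Omega)$, so $t$ is a normaliser. In particular the normalisers span a dense subspace. If a state $\sigma$ of $A'$ restricts to a character of $D'$, then $D'$ lies in its multiplicative domain, so $\sigma(v)=\sum_i\sigma(p_ivp_i)=\sigma(\Delta(v))$ for $v\in\mathcal{S}$, and thus $\sigma=\sigma\circ\Delta$. Finally, if a self-adjoint $t\in A'$ commutes with $D'$, this shows that every character of $\mathrm{C}^*(D',t)$ vanishes on $t-\Delta(t)$. So $D'$ is maximal abelian.
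\end{proof}

We come to the main step. For brevity, an \textit{extension} of a pair will mean a closed embedding into a nuclear diagonal pair with totally disconnected spectrum.

\begin{lem}\label{Gluing}
Let $\alpha,\beta:(C\subset B)\to(D\subset A)$ be closed embeddings, with $A$ nuclear. Then there are an extension $\iota:(D\subset A)\to(D'\subset A')$ and a unitary $u\in\mathcal{N}_{A'}(D')$ such that $u\,\iota\alpha(b)\,u^*=\iota\beta(b)$ for all $b\in B$.
\end{lem}

\begin{proof}
\textit{Step 1: a forest of orbits.} By a \textit{sheet} we mean a copy of some $\Omega_x$ from Lemma \ref{Geometry}, together with its metric $d$ and its representation $\pi_x$. A sheet is partitioned into the orbits of $\pi_x\alpha$, which we call $\alpha$-orbits, and also into $\beta$-orbits. We regard an $\alpha$-orbit and a $\beta$-orbit as different objects even if they agree as sets.

We construct countably many disjoint sheets and match their $\alpha$-orbits with their $\beta$-orbits. As sheets of \textit{depth} $0$ take one copy of $\Omega_x$ for each $x$ in a countable dense subset of $X$. Suppose that $S$ is a sheet of depth $k$ and that $O\subset S$ is an $\alpha$-orbit which has not been matched yet. Pick $\omega\in O$. Since $\beta$ embeds $C$ unitally into $D$, there is $y\in X$ with $y\circ\beta=\chi_\omega\circ\alpha$ on $C$. Add a new copy of $\Omega_y$, of depth $k+1$ and with \textit{parent} $S$, and match $O$ with the $\beta$-orbit of a point with character $y$ in the new sheet. Do this for each unmatched $\alpha$-orbit of $S$ and, with the roles of $\alpha$ and $\beta$ exchanged, for each unmatched $\beta$-orbit of $S$, using a new sheet each time. Then continue with depth $k+1$.

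Let $\Omega$ be the union of all sheets, and let $\pi$ be the direct sum of their representations. It is monomial. It is also faithful, because $\Psi$ is faithful and the characters of the points are dense in $X$. The matching is a bijection between all $\alpha$-orbits and all $\beta$-orbits. Summing the unitaries provided by Lemma \ref{Monomial}(a), we obtain a monomial unitary $u$ on $\ell^2(\Omega)$ with
\begin{equation}\label{intertwine}
u\,\pi\alpha(b)\,u^*=\pi\beta(b)\quad\text{for all }b\in B.
\end{equation}
Each sheet $S$ of positive depth has exactly one orbit $E_S$ which is matched with an orbit of its parent, and $u$ or $u^*$ induces an injection $\tau_S$ of $E_S$ into the parent. We call the sets $\{e,\tau_S(e)\}$ with $e\in E_S$ \textit{bridges}. These are exactly the sets $\{\omega,\omega'\}$ with $u(\omega',\omega)\ne0$, so each point lies on at most two bridges.

\textit{Step 2: distortion along bridges.} We claim that there is a non-decreasing function $\rho:\N\to\N$ with $\rho(r)\ge r$ such that
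\begin{equation}\label{distortion}
d(\tau_S(e),\tau_S(e'))\le\rho(d(e,e'))\quad\text{and}\quad d(e,e')\le\rho\big(d(\tau_S(e),\tau_S(e'))\big)
\end{equation}
for all $S$ and all $e,e'\in E_S$. Given $r$, take $F$ from Lemma \ref{Geometry}(c), and apply closedness of $\alpha$ to each $f\in F$ with $\varepsilon=1/(2|F|)$. By Lemma \ref{Monomial}(b) we get a finite family $F'$ in $\mathcal{N}_B(C)$, depending only on $r$, such that
\begin{equation*}
\sum_{g\in F'}|\pi\alpha(g)(\omega',\omega)|\ge\tfrac12
\end{equation*}
whenever $\omega,\omega'$ lie in one $\alpha$-orbit and $d(\omega,\omega')\le r$. By \eqref{intertwine}, the images of $\omega$ and $\omega'$ under $u$ satisfy the same inequality with $\beta$ in place of $\alpha$. Lemma \ref{Geometry}(b) now bounds the distance between these images in terms of $r$. The same argument applies to $\beta$ and $u^*$, and the claim follows.

\textit{Step 3: a metric on $\Omega$.} A \textit{path} is a finite sequence of points in which any two consecutive points either are distinct points of one sheet, or form a bridge. In the first case the step has length given by $d$, and in the second case it has length $1$. Let $\tilde d(\omega,\omega')$ be the least length of a path from $\omega$ to $\omega'$, or $\infty$ if there is none. Then $\tilde d\le d$ on each sheet. A path of length at most $r$ has at most $r$ steps, with boundedly many options for each, so $(\Omega,\tilde d)$ has bounded geometry.

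Put $\tilde\rho(0)=0$ and $\tilde\rho(r)=r\max\{r,\rho(\tilde\rho(r-1))\}$ for $r\ge1$. We show by induction on $r$ that
\begin{equation}\label{sheets}
\tilde d(\omega,\omega')\le r\ \Longrightarrow\ d(\omega,\omega')\le\tilde\rho(r)\quad\text{for }\omega,\omega'\text{ in one sheet }S.
\end{equation}
Cut a path of length at most $r$ from $\omega$ to $\omega'$ at its visits to $S$. This gives at most $r$ pieces, each of which is a single step inside $S$ or an excursion. An excursion leaves over a bridge into a neighbouring sheet $S'$. Since the sheets form a forest, it returns over a bridge from the same sheet $S'$. Between these two bridges it is a path of length less than $r$ with both ends in $S'$. By induction and \eqref{distortion}, the two ends of the excursion have $d$-distance at most $\rho(\tilde\rho(r-1))$. Adding up the pieces gives \eqref{sheets}.

\textit{Step 4: $(\Omega,\tilde d)$ has property A.} Fix $r\ge1$ and $N\ge2$. We construct probability measures $\nu_\omega$, supported within uniformly bounded distance of $\omega$, such that
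\begin{equation}\label{reiter}
\|\nu_\omega-\nu_{\omega'}\|_1\le3/N
\end{equation}
whenever $\omega,\omega'$ form a bridge, or lie in one sheet with $d(\omega,\omega')\le r$. This suffices, as it gives the bound $3r/N$ whenever $\tilde d(\omega,\omega')\le r$.

Put $r_1=r$ and $r_{l+1}=\rho((2N^2+1)r_l)$ for $1\le l<N$. Let $j,t_1,\ldots,t_{N-1}$ be independent random variables, with $j$ uniform in $\{1,\ldots,N\}$ and $t_l$ uniform in $\{0,\ldots,N^2r_l-1\}$. The \textit{level} of a sheet of depth $k$ is the number $l\in\{1,\ldots,N\}$ with $l\equiv j-k\pmod N$. For each point $\omega$ of a sheet $S$ of positive depth, fix a point $e(\omega)\in E_S$ which is nearest to $\omega$ for $d$. Call $\omega$ \textit{mobile} if $S$ has level $l<N$ and $d(\omega,E_S)\le t_l$. Points of depth $0$ are never mobile. We move a mobile point $\omega$ to $\tau_S(e(\omega))$, which lies in a sheet of level $l+1$, and repeat until we reach a point that is not mobile. Call this random point $R(\omega)$. Then
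\begin{equation}\label{displacement}
\tilde d(\omega,R(\omega))\le N^2(r_1+\ldots+r_{N-1}).
\end{equation}

Consider a bridge $\{e,\tau_S(e)\}$. Unless $S$ has level $N$, which happens with probability $1/N$, the point $e$ is mobile and moves to $\tau_S(e)$. In that case $R(e)=R(\tau_S(e))$.

Now consider two points of one sheet at $d$-distance at most $r$, and move them simultaneously. Suppose that they currently lie in a common sheet $S$ of level $l$, at distance at most $r_l$; this holds at the start. Their current positions are determined by $j,t_1,\ldots,t_{l-1}$. If $S$ has positive depth and $l<N$, their distances to $E_S$ differ by at most $r_l$, so the conditional probability that exactly one of them is mobile is at most $r_l/(N^2r_l)=N^{-2}$. If both are mobile, their chosen nearest points in $E_S$ are at distance at most $(2N^2+1)r_l$. By \eqref{distortion} they then arrive in the parent of $S$ at distance at most $r_{l+1}$. In all other cases both points stop. So with probability at least $1-1/N$, the two points end in a common sheet at $d$-distance at most $r_N$.

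By Lemma \ref{Geometry}(a), choose measures $\mu_\omega$ witnessing property A on all sheets for the parameters $r_N$ and $1/N$. Let $\nu_\omega$ be the expected value of $\mu_{R(\omega)}$. The supports are controlled by \eqref{displacement}, and in both cases above we get $\|\nu_\omega-\nu_{\omega'}\|_1\le1/N+2/N$. This is \eqref{reiter}.

\textit{Step 5: the extension.} The unitary $u$ has propagation $1$. The norm of a monomial operator is the supremum of the moduli of its entries, so Lemma \ref{Geometry}(b) shows that $\pi(n)\in\mathrm{C}^*_u(\Omega)$ for every normaliser $n$. Apply Lemma \ref{Roe} to $\pi(A)\cup\{u\}$ to obtain $(D'\subset A')$. Then $u$ is a normaliser, $\pi$ defines an embedding $\iota$, and \eqref{intertwine} is the required identity.

It remains to see that $\iota$ is closed, and it is enough to check \eqref{closed} for a partial translation $v\in A'$, say of propagation at most $r$. Take $F$ from Lemma \ref{Geometry}(c) for the radius $\tilde\rho(r)$. Let $n\in\mathcal{N}_A(D)$ and $\omega\in\Omega$, and write $\pi(n)\delta_\omega=c\,\delta_{\omega'}$ with $c\in\C$ and $\omega'$ in the sheet of $\omega$. If $v(\omega',\omega)\ne0$, then $d(\omega,\omega')\le\tilde\rho(r)$ by \eqref{sheets}. In any case,
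\begin{equation*}
|\Delta(\pi(n)^*v)(\omega)|=|c|\,|v(\omega',\omega)|\le|c|\sum_{f\in F}|\pi(f)(\omega',\omega)|=\sum_{f\in F}|\Delta(\pi(n^*f))(\omega)|.
\end{equation*}
As $\omega$ was arbitrary, this proves \eqref{closed}.
\end{proof}

The last lemma identifies the ambient algebra of a homogeneous diagonal.

\begin{lem}\label{Recognition}
Let $(D\subset A)$ be a homogeneous, nuclear diagonal pair whose spectrum is totally disconnected and has at least three points. Then the spectrum is a Cantor space and $A\cong\mathcal{O}_2$.
\end{lem}

\begin{proof}
Each projection $p\in D\setminus\{0,\mathbf{1}\}$ defines an embedding of $(\C^2\subset\C^2)$. It is closed, since \eqref{closed} holds with $F=\{\|a\|\mathbf{1}\}$. Commuting projections at distance less than $1$ are equal, so by homogeneity any two projections in $D\setminus\{0,\mathbf{1}\}$ are conjugate by a unitary normaliser. At least one of them is not minimal in $D$, so none is, and the spectrum is a Cantor space.

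Fix such a projection $p$ and write $p=p_1+p_2$ with non-zero projections $p_i\in D$. Choose unitary normalisers with $w_1pw_1^*=p_1$ and $w_2(\mathbf{1}-p)w_2^*=p_2$. Then $s_1=w_1p+w_2(\mathbf{1}-p)$ is an isometry with range projection $p$. It is a normaliser, because its two summands are normalisers with orthogonal sources and orthogonal ranges. In the same way we find a normalising isometry $s_2$ with range projection $\mathbf{1}-p$.

In particular, every non-zero projection in $D$ is equivalent to $\mathbf{1}$, so a proper ideal $I$ of $A$ satisfies $I\cap D=0$. Each character $x$ of $D$ then extends to a state vanishing on $I$, and this state has to be $x\circ\Psi$. Hence $\Psi(I)=0$ and $I=0$. So $A$ is simple.

The map $\lambda(a)=s_1as_1^*+s_2as_2^*$ is an embedding of $(D\subset A)$ into itself. For $a\in A$ and a normaliser $n$ we have
\begin{equation*}
|\Psi(\lambda(n)^*a)|=\sum_{i=1,2}s_i\,|\Psi(n^*s_i^*as_i)|\,s_i^*.
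\end{equation*}
So a family $F$ which satisfies \eqref{closed} for the identity map and both elements $s_i^*as_i$ also does so for $\lambda$ and $a$. Thus $\lambda$ is closed, and there are unitaries with $u_k\lambda(a)u_k^*\to a$ for all $a\in A$. The isometries $u_ks_1$ and $u_ks_2$ satisfy the Cuntz relations. They are approximately central, since $(u_ks_i)a=u_k\lambda(a)u_k^*(u_ks_i)$. A simple, separable, unital, nuclear C$^*$-algebra with an approximately central sequence of unital copies of $\mathcal{O}_2$ is isomorphic to $\mathcal{O}_2$ (\cite[Lemma 3.7]{KP}).
\end{proof}

We can now prove the theorem. Part (ii) is contained in Lemma \ref{Recognition}.

For (i), let $(D_0\subset A_0)$ be a nuclear pair. Embed it into the direct sum of three copies of itself, and apply Lemma \ref{Gluing} to this sum with $\alpha=\beta=\id$. This gives an extension $(D_1\subset A_1)$ whose spectrum has at least three points. We construct a sequence of extensions
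\begin{equation*}
(D_1\subset A_1)\longrightarrow(D_2\subset A_2)\longrightarrow\ldots,
\end{equation*}
which we treat as inclusions. Once $A_k$ is constructed, we fix a countable dense subset $Z_k\subset A_k$. A \textit{task} of stage $k$ consists of finitely many elements $a_1,a_1',\ldots,a_q,a_q'\in Z_k$ and a rational $\varepsilon>0$. An extension of $(D_k\subset A_k)$ \textit{solves} the task if it contains a unitary normaliser $w$ with $\|wa_iw^*-a_i'\|<\varepsilon$ for all $i$. Each stage has countably many tasks, so we can arrange to treat one task at each step, in such a way that every task of stage $k$ is treated at some step $m\ge k$. If some extension of $(D_m\subset A_m)$ solves the task treated at step $m$, let $(D_{m+1}\subset A_{m+1})$ be such an extension. Otherwise, leave the pair unchanged.

Let $(D\subset A)$ be the inductive limit. It is nuclear and $D$ is generated by projections, so by Lemma \ref{Permanence} it is an extension of every $(D_m\subset A_m)$, including $m=0$. To see that it is homogeneous, let $\alpha,\beta:(C\subset B)\to(D\subset A)$ be closed embeddings, let $b_1,\ldots,b_q\in B$, and let $\varepsilon>0$ be rational. Choose $k$ and $a_i,a_i'\in Z_k$ with
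\begin{equation*}
\|a_i-\alpha(b_i)\|<\varepsilon/2\quad\text{and}\quad\|a_i'-\beta(b_i)\|<\varepsilon/2.
\end{equation*}
The task given by these elements and $\varepsilon$ was treated at some step $m$. The extension of $(D\subset A)$ which Lemma \ref{Gluing} provides for $\alpha$ and $\beta$ solves it, and this is also an extension of $(D_m\subset A_m)$. Hence the task is solved by a unitary normaliser $w\in A_{m+1}$. This unitary normalises $D$ and satisfies $\|w\alpha(b_i)w^*-\beta(b_i)\|<2\varepsilon$ for all $i$. Since $B$ is separable, $\alpha\approx\beta$. Lemma \ref{Recognition} now completes the proof of (i).\newline

For (iii), conjugate diagonals give isomorphic pairs, and isomorphisms are closed embeddings. The converse is an instance of Elliott's intertwining argument (cf.\ \cite[Section 2.3]{Ror}). Let $\varphi:(D\subset A)\to(C\subset B)$ and $\psi:(C\subset B)\to(D\subset A)$ be closed embeddings between homogeneous pairs. Starting from $\varphi_1=\varphi$, we choose maps $\varphi_k=\Ad(u_k)\circ\varphi$ and $\psi_k=\Ad(v_k)\circ\psi$, with $u_k$ and $v_k$ unitary normalisers, and increasing finite sets $F_k\subset A$ and $G_k\subset B$ with dense unions, such that $\varphi_k(F_k)\subset G_k$, $\psi_k(G_k)\subset F_{k+1}$, and
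\begin{equation*}
\|\psi_k\varphi_k(a)-a\|<2^{-k}\ \text{ for }a\in F_k,\qquad\|\varphi_{k+1}\psi_k(b)-b\|<2^{-k}\ \text{ for }b\in G_k.
\end{equation*}
This is possible because $\psi\varphi_k$ and $\varphi\psi_k$ are closed by Lemma \ref{Permanence}, so that $\psi\varphi_k\approx\id_A$ and $\varphi\psi_k\approx\id_B$. Comparing with $\varphi_{k+1}\psi_k\varphi_k(a)$, we find $\|\varphi_{k+1}(a)-\varphi_k(a)\|<2^{1-k}$ for $a\in F_k$, and similarly for the $\psi_k$. The two sequences therefore converge pointwise to mutually inverse $^*$-homomorphisms. These map $D$ into $C$ and $C$ into $D$, so the pairs are isomorphic.\newline

For (iv), each infinite minimal subshift $Y\subset\{0,1\}^\Z$ gives a nuclear pair $(\mathcal{C}(Y)\subset\mathcal{C}(Y)\rtimes\Z)$, and there are continuum many such subshifts, for instance the Sturmian ones. Suppose that this pair embeds into a pair $(D\subset A)$ with Cantor spectrum. Let $v$ be the image of the canonical unitary, and let $p_0,p_1\in D$ be the images of the two cylinder projections at the origin. The words occurring in $Y$ correspond to the non-zero products $\prod_jv^{-j}p_{y_j}v^{j}$. So $Y$ is determined by $p_0$ and the automorphism $\Ad(v)|_D$. Now $D$ has only countably many projections. Its unitary normalisers induce only countably many automorphisms, because $A$ is separable and two unitary normalisers at distance less than $1/2$ act in the same way on the projections of $D$. Hence only countably many $Y$ occur for a given pair, and no single diagonal can serve in (i). On the other hand, by (i) every $Y$ occurs for some homogeneous Cantor spectrum diagonal in $\mathcal{O}_2$. So there are at least continuum many conjugacy classes, and there are no more because $\mathcal{O}_2$ is separable. This finishes the proof of the theorem. \hfill\qedsymbol\newline

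We end by discussing the limits of the theorem.

\begin{rmk}
(i) Part (i) of the theorem becomes false if homogeneity is required for all embeddings. In fact there are embeddings $\alpha,\beta$ into a nuclear pair $P$ such that $\iota\alpha\not\approx\iota\beta$ for every embedding $\iota$ of $P$ into a nuclear pair.

Take finite sets $V_k=\{0,\ldots,m_k-1\}$, $k\ge1$, of increasing size, with permutations $g_1,g_2$ of orders $2$ and $3$ whose Schreier graphs form an expander family. By Selberg's theorem, congruence quotients of $\mathrm{PSL}_2(\Z)$ will do (see \cite{Lub}). Identify $V_k$ with the multiples of $k$ in $W_k=\Z/km_k\Z$, and let $W=\bigsqcup_kW_k$. Let $s$ be the shift by one, let $q$ be the indicator function of the zeros of the $W_k$, and let $h_i$ act as $g_i$ on each $V_k$ and trivially elsewhere.

The graph metrics generated by $\{s\}$, $\{s,h_1\}$ and $\{s,h_2\}$ have property A. Indeed, fix $N$, choose $j$ uniformly modulo $N$, and for $k\ge N$ delete the edges from $kv+t$ to $kv+t+1$ with $0\le t<k$ and $t\equiv j$. The remaining components have uniformly bounded size, and each edge is deleted with probability at most $1/N$. So one can average the uniform measures on the components. By Lemma \ref{Roe}, the first metric gives a pair $Q$ containing $s$, $q$ and $c_0(W)$, and the other two give pairs $P_i$ containing $Q$ and $h_i$. Since the diagonals contain $c_0(W)$, all normalisers are monomial, and the inclusions are embeddings. Put $P=P_1\oplus P_2$, and define $\alpha,\beta:Q\oplus Q\to P$ by $\alpha(b,b')=(b,b')$ and $\beta(b,b')=(b',b)$.

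Suppose that $\iota$ embeds $P$ into a nuclear pair which has a unitary normaliser $u$ with $\|u\iota(b,0)u^*-\iota(0,b)\|<1$ for $b=s,q$. In a monomial representation, $u\iota(b,0)u^*$ and $\iota(0,b)$ then have the same support. Fix $k$. By Lemmas \ref{Monomial}(a) and \ref{Geometry}, some $\Omega_x$ contains a copy of $W_k$ as an orbit of $\iota(P_1)$. The unitary $u$ carries it onto a cycle of $\iota(0,s)$ of length $km_k$, and carries its zero to a point in the support of $\iota(0,q)$. Since $\Delta(s^{km_k})$ has finite rank, the character of this point on $P_2$ is evaluation at a point of $W$, which must be the zero of $W_k$. So the image cycle is a copy of $W_k$ as an orbit of $\iota(P_2)$, and $u$ identifies the two copies. Thus $V_k$ injects into $\Omega_x$ in such a way that $g_1$ and $g_2$ are implemented by $\iota(h_1,0)$ and $u^*\iota(0,h_2)u$. By Lemma \ref{Geometry}(b), these move points by a distance which is bounded independently of $k$. Lemma \ref{Geometry}(a) now gives unit vectors $\mu_v^{1/2}$, $v\in V_k$, which are arbitrarily close along edges, while for large $k$ most pairs of them are orthogonal. This contradicts the Poincar\'e inequality for expanders.

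(ii) The diagonals of \cite{SW} have closed embeddings into homogeneous ones, but are not themselves homogeneous. Each of them is the tensor square of a pair containing a non-unitary normalising isometry $s$. If it were homogeneous, the flip would be approximately implemented by unitary normalisers, and one of these, say $u$, would satisfy $\|u(s\otimes\mathbf{1})u^*-\mathbf{1}\otimes s\|<1$. Choose $x$ and a point $\omega\in\Omega_x$ outside the range of $s$, so that the points $s^k\omega$ are distinct. In the monomial representation $\pi_x\otimes\pi_x$, the unitary $u$ would map $(s^k\omega,\omega)$ to $(\eta,s^k\eta')$ for fixed $\eta,\eta'$ and all $k$. This is impossible: approximating $u$ by sums of elementary tensors and using Lemma \ref{Geometry}(b), we see that $u$ changes the first coordinate by a bounded amount.

(iii) The theorem does not classify all Cantor spectrum diagonals in $\mathcal{O}_2$, and its invariant, the collection of pairs admitting a closed embedding, is not K-theoretic. Part (iv) shows that the Connes--Feldman--Weiss theorem has no literal analogue even among homogeneous diagonals.
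\end{rmk}

\begin{que}
\begin{enumerate}
\item[(i)] Is there a homogeneous Cantor spectrum diagonal in $\mathcal{O}_2$ which has a closed embedding into every other one? By part (iii) of the theorem, it would be unique up to conjugacy.
\item[(ii)] Is there a notion of homogeneity relative to K-theory or groupoid homology which leads to a similar theorem for other Kirchberg algebras?
\end{enumerate}
\end{que}

\end{document}
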